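\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,bm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{chunk}[theorem]{}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\mult}{mult}
\renewcommand{\H}{\operatorname{H}}
\newcommand{\dlog}{\operatorname{dlog}}
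\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\x}{\bm{x}}
\newcommand{\y}{\bm{y}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\RR}{\mathsf{R}}

\title[On the sharp lower bound for intersection multiplicities]{On the sharp lower bound for Serre's intersection multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that over every regular local ring, ramified or not, the intersection multiplicity of two modules of complementary dimension is at least the product of their Hilbert--Samuel multiplicities plus the degree of the intersection of their projectivized tangent cones. It equals the product exactly when these cones are disjoint. This proves a conjecture of Skalit. It also removes the liftability hypothesis from a bound of KC and Soto Levins on intersection multiplicities, and sharpens their bounds on lengths and multiplicities of Serre liftable modules.
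\end{abstract}

\maketitle

\section*{Introduction.}

Suppose $(Q,\m,k)$ is a regular local ring, and $M$ and $N$ are nonzero finitely generated $Q$-modules with $\ell(M\otimes_Q N)<\infty$ and $\dim M+\dim N=\dim Q$. This paper determines how small the intersection multiplicity
\[
\chi^Q(M,N)=\sum_{i\geq 0}(-1)^i\ell(\Tor_i^Q(M,N))
\]
can be in terms of the Hilbert--Samuel multiplicities $e(M)$ and $e(N)$.

The inequality $\chi^Q(M,N)\geq e(M)e(N)$ is due to Serre \cite[Chapter V]{Serre} in equal characteristic and to Skalit \cite[Theorem A]{Skalit} for unramified rings of mixed characteristic. Tennison \cite{Tennison} showed that equality holds over any $Q$ when the tangent cones meet only at the origin. Skalit conjectured that, for equidimensional modules over any $Q$, the inequality holds and Tennison's condition is necessary for equality \cite[Conjecture I]{Skalit}. He proved this in equal characteristic and in several unramified cases.

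Less was known for ramified rings. KC and Soto Levins \cite[Theorem 2.1]{KS} obtained $\chi^Q(M,N)\geq e(N)$ when $Q$ is a hypersurface in an unramified regular local ring to which $M$ has a Serre lift. Serre's positivity conjecture, $\chi^Q(M,N)>0$, was recently proved in general by OpenAI \cite{OAIpos}, and further proofs were given by Ma \cite{Ma} and Lau \cite{Lau}. Ma's argument also gives a Hilbert--Kunz multiplicity as a lower bound when one of the modules has characteristic $p$. To our knowledge, the bound $e(M)e(N)$ remained open for ramified rings, and the criterion for equality remained open even for unramified rings of mixed characteristic.

We prove both. Write $\tau(M,N)$ for the sum of the degrees of the irreducible components of the intersection of the projectivized tangent cones of $M$ and $N$; see Definition~\ref{d:tau}. This number is zero exactly when the two are disjoint.

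\begin{introthm}\label{t:A}
Let $Q$ be any regular local ring, and let $M$ and $N$ be nonzero finitely generated $Q$-modules with $\ell(M\otimes_QN)<\infty$ and $\dim M+\dim N=\dim Q$. Then
\[
\chi^Q(M,N)\geq e(M)e(N)+\tau(M,N).
\]
Moreover, $\chi^Q(M,N)=e(M)e(N)$ if and only if $\tau(M,N)=0$.
\end{introthm}

For local rings of smooth varieties, a bound with such a degree term goes back to Fulton and Lazarsfeld \cite{FL}; see \cite[Section 12.4]{Fulton}. Our proof does not use positivity, so it also reproves it.

The difference $\chi^Q(M,N)-e(M)e(N)$ is an intersection number of strict transforms on the blow-up of the closed point, and its non-negativity was studied by Dutta \cite{Dutta}. We treat it by Gabber's method \cite{Berthelot}: pass to a regular alteration, embed that in a regular scheme, and use positivity of the normal bundle. Alterations dominating the blow-up occur already in \cite{KR} and \cite{Lau}. The obstacle to applying the method on the blow-up itself is that the exceptional divisor has negative normal bundle. We therefore replace Gabber's ambient projective space by a scheme on which the exceptional divisor is a monomial and whose boundary is transverse to the alteration. This is a familiar device in logarithmic geometry. The normal bundle then becomes a quotient of a logarithmic tangent bundle, in which the negative direction does not appear.

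Theorem~\ref{t:A} has consequences for liftings. Suppose $Q$ surjects onto $R$, let $L$ be a finitely generated $Q$-module, and set $M=L\otimes_QR$. Following \cite{KS}, call $L$ a \emph{Serre lift} of $M$ if $\dim Q-\dim L=\dim R-\dim M$, and a \emph{lift} if $\Tor_i^Q(L,R)=0$ for $i>0$.

\begin{introthm}\label{t:B}
Let $Q\to R$ be a surjection with $Q$ regular local, and let $L$ be a Serre lift of a nonzero $R$-module $M$.
\begin{enumerate}
\item Let $N$ be a nonzero finitely generated $R$-module with $\ell(M\otimes_RN)<\infty$ and $\dim M+\dim N=\dim R$. If $Q$ is unramified, or if $\depth L+\depth N\geq\dim Q-1$, then
\[
\ell(M\otimes_RN)\geq e(L)e(N)+\tau(L,N).
\]
\item If $Q$ is unramified, or if $L$ is a lift of $M$, then $e(M)\geq e(L)e(R)$.
\end{enumerate}
\end{introthm}

For unramified $Q$, the argument of \cite[Theorem 2.1]{KS} gives (1) without the term $\tau(L,N)$. Part (2) extends \cite[Corollary 2.2]{KS}, where $M$ is assumed Cohen--Macaulay of finite projective dimension.

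The final section shows that the bound in Theorem~\ref{t:A} is attained for every value of $\tau$. We have not removed the depth hypothesis in Theorem~\ref{t:B}(1) for ramified $Q$, and we do not settle the Length Conjecture of Iyengar, Ma and Walker \cite[Conjecture 1]{IMW}; see Remark~\ref{r:open}.

\section{Intersection multiplicities.}

\noindent From here on, modules are finitely generated and $(Q,\m,k)$ is a regular local ring of dimension $d$. We call $Q$ unramified if it contains a field, or if its residue characteristic $p$ is not in $\m^2$. We write $\gr$ for the associated graded with respect to the maximal ideal.

\begin{chunk}\label{c:chi}
Let $X$ be a regular scheme, separated and of finite type over $Q$. Its \emph{closed fiber} is the fiber over $\m$. Let $\cF$ and $\cG$ be bounded complexes with coherent cohomology, whose supports meet in a subset of the closed fiber that is proper over $k$. Set
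\[
\chi^X(\cF,\cG)=\sum_i(-1)^i\ell_Q\bigl(\H^i(X,\cF\otimes^{\LL}\cG)\bigr),
\]
and write $\chi^X(Y,Z)=\chi^X(\cO_Y,\cO_Z)$ for closed subschemes. This pairing depends only on classes in the Grothendieck groups $G_0$ of the two supports. For $\phi\colon X'\to X$ proper, the projection formula gives $\chi^X(\RR\phi_*\cF,\cG)=\chi^{X'}(\cF,\LL\phi^*\cG)$. We use two theorems repeatedly.
\begin{enumerate}
\item[(i)] \emph{Vanishing} (Gillet--Soul\'e \cite[Section 5]{GS}; see also Roberts \cite{Roberts}). If the codimensions of the supports of $\cF$ and $\cG$ have sum greater than $\dim X$, then $\chi^X(\cF,\cG)=0$.
\item[(ii)] \emph{Koszul complexes} (Serre \cite[Chapter IV, Theorem 1]{Serre}). Let $\x=x_1,\dots,x_r$ lie in the maximal ideal of a noetherian local ring, and let $N$ be a module with $\ell(N/\x N)<\infty$. The Euler characteristic of the Koszul complex $K(\x;N)$ is $e(\x;N)$ if $\dim N=r$, and is zero otherwise. In particular, it is non-negative.
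\end{enumerate}
\end{chunk}

\begin{definition}\label{d:tau}
For a nonzero $Q$-module $M$, let $\Theta(M)\subseteq\PP^{d-1}_{\bar k}$ be the union of the components of dimension $\dim M-1$ of the projective support of $\gr M\otimes_k\bar k$. It is empty when $\dim M=0$. Set
\[
\tau(M,N)=\sum_{W}\deg W,
\]
where $W$ runs over the irreducible components of $\Theta(M)\cap\Theta(N)$, each with its reduced structure.
\end{definition}

The projective support of $\gr M$ is the intersection of the exceptional divisor with the strict transform of $\Supp M$ in the blow-up of $\m$. For a prime $\p$, the scheme $\Proj\gr(Q/\p)$ is equidimensional, as $Q$ is universally catenary. Hence $\Theta(M)$ is the union of the $\Theta(Q/\p)$ over the primes $\p\in\Supp M$ with $\dim Q/\p=\dim M$. In particular, for equidimensional $M$ and $N$, one has $\tau(M,N)=0$ if and only if $\gr M\otimes_{\gr Q}\gr N$ has finite length. Thus Theorem~\ref{t:A} contains Skalit's conjecture.

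Call $Q$ \emph{geometric} if $k$ is algebraically closed and $Q$ is the localization at a maximal ideal of a finitely generated algebra over a complete discrete valuation ring $V$, with $V\to Q$ inducing an isomorphism of residue fields. Reduction to this case is the first step in Gabber's proof \cite{Berthelot}. We need a version that retains the tangent cones.

\begin{lemma}\label{l:approx}
Suppose $\ell(M\otimes_QN)<\infty$. There are a geometric regular local ring $Q'$ with $\gr Q'\cong\gr Q\otimes_k\bar k$ and $Q'$-modules $M'$ and $N'$ such that
\[
\gr M'\cong\gr M\otimes_k\bar k,\qquad \gr N'\cong\gr N\otimes_k\bar k
\]
as graded modules, and $\ell(\Tor_i^{Q'}(M',N'))=\ell(\Tor_i^Q(M,N))$ for all $i$.
\end{lemma}

\begin{proof}
After a flat local extension whose maximal ideal is generated by $\m$, we may assume $Q$ is complete and $k=\bar k$. By Cohen's theorem,
\[
Q=V[[x_1,\dots,x_d]]/(\varpi-f),\qquad f\in(x_1,\dots,x_d),
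\]
where $V$ is a complete discrete valuation ring with uniformizer $\varpi$ and residue field $k$. In equal characteristic, take $V=k[[\varpi]]$ and $f=0$.

Choose finite free resolutions $F$ of $M$ and $G$ of $N$ that lift the minimal graded free resolutions of $\gr M$ and $\gr N$; see \cite{RS}. This means the following. The basis elements carry degrees, which are zero on $F_0$ and $G_0$. An entry of a differential from a basis element of degree $u$ to one of degree $v$ lies in $\m^{\max(u-v,0)}$. The graded complexes associated to the resulting filtrations are the given graded resolutions.

The complex $C=F\otimes_QG$ has homology of finite length, and hence so does $\Hom_Q(C,C)$. So there are an integer $c\geq1$ and maps $\sigma_j$ with $\partial\sigma_j+\sigma_j\partial=x_j^c$ on $C$ for $1\leq j\leq d$. Fix $\nu\geq2$ greater than $dc$ and all the differences $u-v$.

Lift the matrices of $\partial_F$, $\partial_G$ and the $\sigma_j$ to $V[[\x]]$. Every entry of $\partial_F^2$, $\partial_G^2$ and $\partial\sigma_j+\sigma_j\partial-x_j^c$ is then a multiple of $\varpi-f$. This is a finite system of polynomial equations over $V[\x]$, whose unknowns are $f$, the matrix entries and the multipliers. By Artin approximation \cite[Theorem 1.10]{Artin}, it has a solution in a local \'etale neighborhood $A$ of $V[\x]_{(\varpi,\x)}$ that agrees with the given solution modulo $(\varpi,\x)^\nu$.

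Let $f'$ be the new value of $f$ and put $Q'=A/(\varpi-f')$. This ring is geometric and regular of dimension $d$, with maximal ideal $\m'=(\x)$, and $Q'/\m'^\nu=Q/\m^\nu$. The solution gives complexes $F'$ and $G'$ over $Q'$, which agree with $F$ and $G$ modulo $\m^\nu$. By the choice of $\nu$, they are filtered with the same associated graded complexes as $F$ and $G$. They are therefore acyclic, and $M'=\H_0(F')$ and $N'=\H_0(G')$ have the required associated graded modules.

Each $x_j^c$ is null-homotopic on $C'=F'\otimes G'$, so $C'$ has homology of finite length. The cone of a null-homotopic map splits, so
\[
C'/(x_1^c,\dots,x_d^c)C'\simeq K(x_1^c,\dots,x_d^c;C')\cong\bigoplus_iC'[i]^{\oplus\binom di},
\]
and the same holds for $C$. The complexes on the left are the same for $C$ and $C'$, because $\nu>dc$. Hence
\[
(1+t)^d\sum_i\ell(\H_i(C))t^i=(1+t)^d\sum_i\ell(\H_i(C'))t^i,
\]
which gives the last assertion.
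\end{proof}

For the rest of this section, assume $k$ is algebraically closed. The next formula is \cite[Example 20.4.3]{Fulton} when $X=\Spec Q$. We include a proof since we shall iterate it.

\begin{lemma}\label{l:blowup}
Let $X$ be obtained from $\Spec Q$ by a possibly empty sequence of blow-ups at closed points. Let $Y$ and $Z$ be integral closed subschemes of codimensions $b\geq1$ and $a\geq1$, with $a+b=d$, that meet only in the closed fiber. Let $\beta\colon X'\to X$ be the blow-up of a closed point $x\in Y\cap Z$, with strict transforms $Y'$ and $Z'$. Then
\[
\chi^X(Y,Z)=e(\cO_{Y,x})\,e(\cO_{Z,x})+\chi^{X'}(Y',Z').
\]
\end{lemma}

\begin{proof}
The cone of $\cO_Y\to\RR\beta_*\cO_{Y'}$ is supported at $x$, and $\chi^X(k(x),\cO_Z)=0$ since $Z\neq X$. Thus $\chi^X(Y,Z)=\chi^{X'}(\cO_{Y'},\LL\beta^*\cO_Z)$. Let $\iota\colon E\cong\PP^{d-1}_k\to X'$ be the exceptional divisor, and write
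\[
[\LL\beta^*\cO_Z]=[\cO_{Z'}]+\iota_*\alpha,\qquad \alpha\in G_0(E)=\mathbb Z[h]/(h^d),\quad h=[\cO_E(1)]-1.
\]
Apply $\LL\iota^*$. The left side becomes the pullback of $[k(x)\otimes^{\LL}\cO_Z]=0$, and the right side becomes $[\cO_{Z'\cap E}]-h\alpha$.

The subscheme $Z'\cap E$ has codimension $a\leq d-1$ and degree $e(\cO_{Z,x})$ in $E$. Therefore $\alpha\equiv e(\cO_{Z,x})h^{a-1}$ modulo $h^a$. Likewise, $[\cO_{Y'\cap E}]\equiv e(\cO_{Y,x})h^b$ modulo $h^{b+1}$. As $h^{d-1}$ is the class of a point,
\[
\chi^{X'}(\cO_{Y'},\iota_*\alpha)=\chi\bigl(E,[\cO_{Y'\cap E}]\,\alpha\bigr)=e(\cO_{Y,x})\,e(\cO_{Z,x}).\qedhere
\]
\end{proof}

\begin{chunk}\label{c:gabber}
We recall Gabber's reduction to the normal bundle. Let $Y\subseteq P$ be a closed immersion of regular schemes as in \ref{c:chi}, with $Y$ integral and projective over $Q$. Let $\mathcal I$ be its ideal and $\cN$ its normal bundle, of rank $n$. Let $Z\subseteq P$ be an integral closed subscheme that meets $Y$ only in the closed fiber. Then
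\[
\chi^P(Y,Z)=\chi^{\cN}(\cO_Y,\gr_{\mathcal I}\cO_Z),
\]
where $Y\subseteq\cN$ is the zero section; see \cite[6.1.4]{Berthelot} or \cite[Lemma 4.1]{Lau}.

The normal cone $\Spec\gr_{\mathcal I}\cO_Z$ has dimension $\max_y\dim\cO_{Z,y}$, where $y$ runs over the closed points of $Y\cap Z$. Suppose this is at most $n$. Each subvariety $C$ of the cone lies in $\cN|_T$ for a projective $k$-variety $T\subseteq Y\cap Z$. Write $0^!$ for intersection with the zero section. By Riemann--Roch \cite[Theorem 18.3]{Fulton}, the number $\chi^{\cN}(Y,C)$ equals $\deg0^![C]$ if $\dim C=n$, and is zero if $\dim C<n$. Consequently,
\[
\chi^P(Y,Z)=\sum_Cm_C\deg0^![C],
\]
where $C$ runs over the $n$-dimensional components of the cone, with multiplicities $m_C>0$. The sum is empty if $\dim\cO_{Z,y}<n$ for all $y$.
\end{chunk}

The following lemma is an elementary case of the positivity of cones in vector bundles; compare \cite[Section 12.1]{Fulton}. Say that a vector bundle on a projective $k$-variety is \emph{admissible} if it has a filtration by subbundles in which each successive quotient is a quotient of a direct sum of nef line bundles.

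\begin{lemma}\label{l:nef}
Let $\cN$ be a quotient bundle of rank $n$ of an admissible bundle on a projective $k$-variety $T$. Then $\deg0^![C]\geq0$ for every $n$-dimensional subvariety $C\subseteq\cN$.
\end{lemma}

\begin{proof}
Call a bundle on $T$ \emph{good} if, for every subvariety $C$ of its total space, $0^![C]$ is a sum of classes $c_1(\cL_1)\cdots c_1(\cL_s)\cap[T']$, with $s\geq0$, the $\cL_i$ nef, and $T'\subseteq T$ a subvariety. Such classes of dimension zero have non-negative degree by Kleiman's theorem \cite{Kleiman}. It therefore suffices to show that $\cN$ is good. The zero bundle is good.

If $q\colon\mathcal E\to\mathcal E''$ is a surjection of bundles, then $0^![C]=0^![q^{-1}C]$. So a quotient of a good bundle is good.

Suppose $\mathcal E'\subseteq\mathcal E$ is a good subbundle whose quotient is a nef line bundle $\cL$. Then $\mathcal E'$ is a Cartier divisor in $\mathcal E$, and its line bundle is the pullback of $\cL$. Its intersection with $[C]$ is an effective cycle if $C\not\subseteq\mathcal E'$, and is $c_1(\cL)\cap[C]$ otherwise. Intersecting further with the zero section of $\mathcal E'$ shows that $\mathcal E$ is good.

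Finally, suppose $\mathcal E'$ is good and $\mathcal E/\mathcal E'$ is a quotient of a sum $\bigoplus\cL_i$ of nef line bundles. The fiber product $\mathcal E\times_{\mathcal E/\mathcal E'}\bigoplus\cL_i$ is good by the previous paragraph, and it surjects onto $\mathcal E$. By induction on the length of the filtration, admissible bundles are good, and hence so is $\cN$.
\end{proof}

\section{Strict transforms.}

\begin{chunk}\label{c:setup}
In this section $Q$ is geometric. Let $Y$ and $Z$ be integral closed subschemes of $\Spec Q$ of dimensions $a\geq1$ and $b\geq1$, with $a+b=d$, that meet only at the closed point. Let $X_1$ be the blow-up of that point, and let $Y_1$ and $Z_1$ be the strict transforms. Their intersection $W$ lies in the exceptional divisor $\PP^{d-1}_k$. Fix a finite set $\Pi$ of closed points of $W$, possibly empty, such that
\begin{equation}\label{e:star}
\sum_{x\in\Pi}\mult_x\Gamma\leq\deg\Gamma\quad\text{for every integral curve }\Gamma\subseteq W.\tag{$*$}
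\end{equation}

Let $X$ be the blow-up of $X_1$ along $\Pi$, with strict transforms $Y_2$ and $Z_2$. The closed fiber of $X$ is the strict normal crossings divisor $E_1+E_2$, where $E_1$ is the strict transform of $\PP^{d-1}_k$ and $E_2$ is the exceptional divisor over $\Pi$. For $J\subseteq\{1,2\}$, put
\[
E_J=\bigcap_{l\in J}E_l,\qquad \partial E_J=E_J\cap\bigcup_{l\notin J}E_l,\qquad E_J^\circ=E_J\setminus\partial E_J,
\]
with $E_\emptyset=X$. For $J\neq\emptyset$, the scheme $E_J$ is smooth over $k$. We write $\cT_{E_J}(-\log\partial E_J)$ for its logarithmic tangent bundle.
\end{chunk}

\begin{lemma}\label{l:log}
Let $J\neq\emptyset$, and let $T\to E_J$ be a morphism from a projective $k$-variety, with image in $Y_2\cap Z_2$. The pullback of $\cT_{E_J}(-\log\partial E_J)$ to $T$ is a quotient of a direct sum of nef line bundles.
\end{lemma}

\begin{proof}
Put $\Delta=E_1\cap E_2$. Each component of $\Delta$ is a $\PP^{d-2}$ with empty boundary. Each component of $E_2$ is a $\PP^{d-1}$ with a hyperplane as boundary, so its logarithmic tangent bundle is $\cO(1)^{\oplus(d-1)}$. In both cases the bundle is globally generated.

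The remaining case is the blow-up $\beta\colon E_1\to\PP^{d-1}$ of $\Pi$, whose boundary is the exceptional divisor $\Delta$. In a chart $z_1=u$, $z_j=uw_j$, one has
\[
u\,\partial_{z_1}=u\,\partial_u-\sum_jw_j\partial_{w_j},\qquad u\,\partial_{z_j}=\partial_{w_j}.
\]
Hence $\cT_{E_1}(-\log\Delta)=(\beta^*\cT_{\PP^{d-1}})(-\Delta)$. By the Euler sequence, this is a quotient of $\cL^{\oplus d}$, where $\cL=(\beta^*\cO(1))(-\Delta)$.

The bundle $\cL$ is ample on $\Delta$. An integral curve in $E_1\cap Y_2\cap Z_2$ that is not contained in $\Delta$ is the strict transform of a curve $\Gamma\subseteq W$. On it, $\cL$ has degree $\deg\Gamma-\sum_{x\in\Pi}\mult_x\Gamma$, which is non-negative by \eqref{e:star}. So $\cL$ is nef on $E_1\cap Y_2\cap Z_2$, and its pullback to $T$ is nef.
\end{proof}

\begin{proposition}\label{p:key}
In the notation of \ref{c:setup}, one has $\chi^X(Y_2,Z_2)\geq0$.
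\end{proposition}

\begin{proof}
\emph{Step 1: an alteration.} Spread $Y_2$ out to an integral scheme of finite type over $V$. If this scheme is flat over $V$, apply de Jong's theorem \cite[Theorem 6.5]{deJong} to it and its special fiber. Otherwise it is a $k$-variety, and we apply \cite[Theorem 4.1]{deJong} to it and its fiber over $\m$. In either case we obtain a regular quasi-projective alteration on which the preimage of the chosen closed subset is the support of a strict normal crossings divisor.

Base change to $Q$. This gives a regular integral scheme $Y'$, projective over $Q$, and a morphism $\phi\colon Y'\to X$ that is generically finite of some degree $\delta\geq1$ onto $Y_2$. The Cartier divisor $\phi^*(E_1+E_2)$ is supported on the divisor just obtained. Its components $D_1,\dots,D_m$ therefore have strict normal crossings, and each is a smooth projective $k$-variety. Write
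\[
\phi^*E_l=\sum_{i=1}^mc_{li}D_i\quad(l=1,2),\qquad c_{li}\geq0,\quad c_{1i}+c_{2i}>0.
\]
By the dimension formula, $\dim\cO_{Y',y}=a$ at every closed point $y$.

In $G_0(Y_2)$, the class of $\RR\phi_*\cO_{Y'}$ is $\delta[\cO_{Y_2}]$ plus classes with smaller support. Vanishing and the projection formula give
\begin{equation}\label{e:alt}
\delta\,\chi^X(Y_2,Z_2)=\chi^{Y'}(\cO_{Y'},\LL\phi^*\cO_{Z_2}).
\end{equation}

\emph{Step 2: the ambient scheme.} Choose a very ample line bundle $\mathcal A$ on $Y'$ such that each $\mathcal A(D_i)$ is globally generated. These $m+1$ bundles define a closed immersion of $Y'$ into a product $B$ of projective spaces over $Q$. By construction, there are line bundles $\cL_i$ on $B$ that restrict to $\cO_{Y'}(D_i)$.

Let $U\to B\times_QX$ be the scheme parametrizing sections $t_i$ of $\cL_i$ for $1\leq i\leq m$, together with isomorphisms
\[
\theta_l\colon\bigotimes_i\cL_i^{\otimes c_{li}}\longrightarrow\cO_X(E_l)\qquad(l=1,2).
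\]
Locally, $U$ is the product of $B\times_QX$ with $\mathbb A^m\times\mathbb G_m^2$. In particular, it is smooth over $X$. Let $s_l$ be the canonical section of $\cO_X(E_l)$, and let $P\subseteq U$ be defined by the vanishing of
\[
g_l=s_l-\theta_l\prod_it_i^{c_{li}}\qquad(l=1,2).
\]
Let $\pi\colon P\to X$ be the projection, and let $S_i\subseteq P$ be the subscheme $t_i=0$.

For $I\subseteq\{1,\dots,m\}$, let $S_I^\circ\subseteq P$ be the locally closed subscheme on which $t_i=0$ for $i\in I$ and $t_i$ is invertible for $i\notin I$. Put
\[
J(I)=\{l: c_{li}>0\text{ for some }i\in I\}.
\]
Under these conditions on the $t_i$, the equation $g_l=0$ reads $s_l=0$ if $l\in J(I)$. If $l\notin J(I)$, it says that $s_l$ is invertible and it determines $\theta_l$. Hence
\begin{equation}\label{e:strata}
\pi\colon S_I^\circ\longrightarrow E_{J(I)}^\circ\quad\text{is smooth},
\end{equation}
and $S_I^\circ$ is regular of codimension $|I|+2$ in $U$.

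It follows that at each point of $S_I^\circ$, the $|I|+2$ equations $g_1$, $g_2$ and $t_i$ $(i\in I)$ are part of a regular system of parameters of $U$. Thus $P$ is regular, $g_1,g_2$ is a regular sequence along $P$, and $\sum S_i$ is a strict normal crossings divisor on $P$. Each $S_i$ is a regular scheme of finite type over $E_1$ or $E_2$, so it is smooth over $k$.

The canonical sections of the $\cO_{Y'}(D_i)$ and the canonical isomorphisms $\cO_{Y'}(\sum_ic_{li}D_i)\cong\phi^*\cO_X(E_l)$ define a lift $Y'\to P$ of $\phi$. It is a closed immersion because its composite to $B$ is one, and $Y'\cap S_i=D_i$ as schemes. Let $\cN$ be its normal bundle, of rank $n$. Then $\dim\cO_{P,y}=a+n$ at every closed point $y$ of $Y'$.

\emph{Step 3: the pullback of $Z_2$ is effective.} The morphism $\pi$ need not be flat. Nevertheless, we claim that $\pi^{-1}(Z_2)$ has codimension at least $a$ in $P$. Take $\eta\in S_I^\circ$ with $z=\pi(\eta)\in Z_2$. By \eqref{e:strata},
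\[
\dim\cO_{P,\eta}=|I|+\dim\cO_{S_I^\circ,\eta}\geq|I|-|J(I)|+\dim\cO_{X,z}.
\]
If $I=\emptyset$, the right side is $\dim\cO_{X,z}\geq a$. Otherwise $z$ lies in the closed fiber, so it is not the generic point of $Z_2$, and the right side is at least $1-2+(a+1)=a$. This proves the claim.

We may therefore write
\[
[\LL\pi^*\cO_{Z_2}]=\sum_jm_j[\cO_{Z_j'}]\quad\text{in }G_0(\pi^{-1}(Z_2)),
\]
with distinct integral $Z_j'$ of codimension at least $a$. Here, when $Z_j'$ has codimension $a$, the coefficient $m_j$ is the Euler characteristic of $\LL\pi^*\cO_{Z_2}$ at the generic point of $Z_j'$. Locally, this complex is the Koszul complex of $g_1,g_2$ on the flat pullback of $\cO_{Z_2}$ to $U$. So $m_j\geq0$ for these $j$, by \ref{c:chi}(ii).

By \eqref{e:alt} and the projection formula for $Y'\to P$,
\[
\delta\,\chi^X(Y_2,Z_2)=\sum_jm_j\,\chi^P(Y',Z_j').
\]
At closed points $y$ of $Y'\cap Z_j'$ one has $\dim\cO_{Z_j',y}\leq n$, with strict inequality if $Z_j'$ has codimension greater than $a$. By \ref{c:gabber}, the right side is a non-negative combination of numbers $\deg0^![C]$. Here $C$ is an $n$-dimensional subvariety of $\cN|_T$, and $T$ is a closed subvariety of $\phi^{-1}(Y_2\cap Z_2)$. By Lemma~\ref{l:nef}, it remains to show that $\cN|_T$ is a quotient of an admissible bundle for every such $T$.

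\emph{Step 4: the normal bundle.} Since $T$ is irreducible and lies in the closed fiber, it is contained in some $D_i$. Put
\[
S=S_i,\qquad \partial S=\sum_{j\neq i}S_j\cap S,\qquad J=J(\{i\}),\qquad \cT=\cT_S(-\log\partial S).
\]
We show that $\cT|_T$ surjects onto $\cN|_T$ and is admissible.

As $Y'\cap S=D_i$, the bundle $\cN|_{D_i}$ is the normal bundle of the smooth $k$-variety $D_i$ in the smooth $k$-scheme $S$. So there is a natural map $\cT|_{D_i}\to\cN|_{D_i}$. Let $y\in D_i$ be a closed point. The image of the fiber of $\cT$ in the tangent space of $S$ at $y$ is the common kernel of the differentials $dt_j$, for those $j\neq i$ with $y\in D_j$. These differentials stay linearly independent on the tangent space of $D_i$, because $\sum D_j$ has strict normal crossings. Their common kernel and the tangent space of $D_i$ therefore span the tangent space of $S$. Hence $\cT|_{D_i}\to\cN|_{D_i}$ is surjective.

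Next, $S$ maps to $B_k\times_kE_J$, where $B_k=B\otimes_Qk$, and the preimage of $\partial E_J$ is contained in $\partial S$. Trivialize all the line bundles locally. We claim that the following forms together are a local basis of $\Omega_{S/k}(\log\partial S)$:
\begin{enumerate}
\item[(a)] the pullback of a local basis of $\Omega_{B_k/k}\oplus\Omega_{E_J/k}(\log\partial E_J)$;
\item[(b)] the forms $\dlog t_j$ for $j\neq i$, and $\dlog\theta_l$ for $l\in J$.
\end{enumerate}
If $J=\{1,2\}$, then $S$ is locally $B_k\times E_J\times\mathbb A^{m-1}\times\mathbb G_m^2$, and the claim is clear.

Suppose $J=\{1\}$; the case $J=\{2\}$ is symmetric. Then $S$ is cut out of that product by the single equation
\[
s_2=\theta_2\prod_{j\neq i}t_j^{c_{2j}}.
\]
Near a point where $s_2\neq0$, this equation eliminates $\theta_2$, and the claim follows. Near a point where $s_2=0$, choose \'etale coordinates on $B_k\times E_1$ of which $s_2$ is one. The remaining coordinates, the $t_j$, $\theta_1$ and $\theta_2$ are then \'etale coordinates on $S$. The relation
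\[
\dlog s_2=\dlog\theta_2+\sum_{j\neq i}c_{2j}\dlog t_j
\]
allows us to replace $\dlog\theta_2$ by $\dlog s_2$ in the corresponding basis. This proves the claim, whether or not the characteristic of $k$ divides the $c_{lj}$.

A change of trivializations multiplies the $t_j$ and $\theta_l$ by units from $B_k\times E_J$. So the forms in (b) are globally defined modulo those in (a). Dualizing and restricting to $T$ gives an exact sequence of vector bundles
\[
0\longrightarrow\cO_T^{\oplus(m-1+|J|)}\longrightarrow\cT|_T\longrightarrow\cT_{B_k}|_T\oplus\bigl(\phi^*\cT_{E_J}(-\log\partial E_J)\bigr)|_T\longrightarrow0.
\]
The bundle $\cT_{B_k}$ is globally generated, and Lemma~\ref{l:log} applies to the last summand. Thus $\cT|_T$ is admissible, as required.
\end{proof}

\section{Main Results.}

\begin{proof}[Proof of Theorem~\ref{t:A}]
If $\dim M=0$, then $\chi^Q(M,N)=\ell(M)\rank N=e(M)e(N)$ and $\tau(M,N)=0$. By symmetry, we may assume both dimensions are positive. Dimensions, multiplicities and $\tau$ depend only on associated graded modules. By Lemma~\ref{l:approx}, we may therefore assume $Q$ is geometric.

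Let $\p$ and $\q$ run over the primes of maximal dimension in $\Supp M$ and $\Supp N$, respectively. Vanishing and the additivity formula for multiplicities give
\[
\chi^Q(M,N)-e(M)e(N)=\sum_{\p,\q}\ell(M_\p)\,\ell(N_\q)\bigl(\chi^Q(Q/\p,Q/\q)-e(Q/\p)e(Q/\q)\bigr).
\]
The set $\Theta(M)\cap\Theta(N)$ is the union of the sets $\Theta(Q/\p)\cap\Theta(Q/\q)$, and each of its components is a component of one of them. Hence
\[
\tau(M,N)\leq\sum_{\p,\q}\tau(Q/\p,Q/\q),
\]
and the left side is zero only if every term on the right is zero. It thus suffices to treat $M=Q/\p$ and $N=Q/\q$.

Put $Y=\Spec Q/\p$ and $Z=\Spec Q/\q$, and use the notation of \ref{c:setup}. As a set, $W=\Theta(M)\cap\Theta(N)$. Let $W_1,\dots,W_r$ be its irreducible components, with their reduced structures. For each $j$, choose a general linear subspace $\Lambda_j\subseteq\PP^{d-1}$ of codimension $\dim W_j$. It meets $W_j$ in exactly $\deg W_j$ distinct points, none of which lies on another component of $W$. Let $\Pi$ be the union of the sets $W_j\cap\Lambda_j$, so that $|\Pi|=\tau(M,N)$.

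We check \eqref{e:star}. An integral curve $\Gamma\subseteq W$ lies in some $W_j$, and then $\Gamma\cap\Pi\subseteq\Lambda_j$. Since $W_j\cap\Lambda_j$ is finite, some hyperplane contains $\Lambda_j$ but not $\Gamma$. B\'ezout's theorem, applied to $\Gamma$ and this hyperplane, gives \eqref{e:star}.

Apply Lemma~\ref{l:blowup} at the closed point of $\Spec Q$, and then at each point of $\Pi$:
\[
\chi^Q(M,N)=e(M)e(N)+\sum_{x\in\Pi}e(\cO_{Y_1,x})\,e(\cO_{Z_1,x})+\chi^X(Y_2,Z_2).
\]
Each term of the sum is at least one, and the last term is non-negative by Proposition~\ref{p:key}. This proves the inequality. If $\tau(M,N)=0$, then $Y_1$ and $Z_1$ are disjoint, so only the first term survives.
\end{proof}

The bound extends to proper intersections of positive dimension.

\begin{corollary}\label{c:proper}
Let $M$ and $N$ be nonzero $Q$-modules, and suppose that $r=\dim(M\otimes_QN)$ equals $\dim M+\dim N-d$. Then
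\[
\sum_\p\chi^{Q_\p}(M_\p,N_\p)\,e(Q/\p)\geq e(M)e(N),
\]
where $\p$ runs over the primes in $\Supp(M\otimes_QN)$ with $\dim Q/\p=r$.
\end{corollary}

\begin{proof}
Passing to $Q[t]_{\m Q[t]}$, we may assume $k$ is infinite. Choose $\x=x_1,\dots,x_r$ in $\m$ generating a reduction of the maximal ideal of $Q/\ann(M\otimes_QN)$. We compute the Euler characteristic of $K(\x;M\otimes_Q^{\LL}N)$ in two ways.

First apply \ref{c:chi}(ii) to each $\Tor_i^Q(M,N)$. By the additivity formula, the Euler characteristic is the left side of the desired inequality.

On the other hand, it equals $\sum_i(-1)^i\chi^Q(M,\H_i(\x;N))$. Put $s=\dim N/\x N$. Krull's theorem and Serre's dimension inequality \cite[Chapter V, Theorem 3]{Serre} give $s=\dim N-r=d-\dim M$. Let $\q$ run over the primes of dimension $s$ in $\Supp(N/\x N)$, and let $n_\q\geq0$ be the Euler characteristic of $K(\x;N_\q)$. By vanishing and Theorem~\ref{t:A}, our number is
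\[
\sum_\q n_\q\,\chi^Q(M,Q/\q)\geq e(M)\sum_\q n_\q\,e(Q/\q).
\]
Choose $\y=y_1,\dots,y_s$ in $\m$ generating a reduction of the maximal ideal of $Q/\ann(N/\x N)$. Applying \ref{c:chi}(ii) to each $\H_i(\x;N)$ identifies the last sum with the Euler characteristic of $K(\x,\y;N)$. This is $e(\x,\y;N)$, which is at least $e(N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:B}]
(1) We have $L\otimes_QN\cong M\otimes_RN$ and $\dim L+\dim N=\dim Q$. By Theorem~\ref{t:A}, it suffices to show
\begin{equation}\label{e:chi1}
\ell(L\otimes_QN)\geq\chi^Q(L,N).
\end{equation}
For unramified $Q$, this is the non-negativity of the first partial Euler characteristic, due to Lichtenbaum \cite{Lichtenbaum} and Hochster \cite{Hochster}. For any $Q$, the module $\Tor_i^Q(L,N)$ vanishes for $i>\dim Q-\depth L-\depth N$, by \cite[Chapter V, Theorem 4]{Serre}. Under the depth hypothesis, the two sides of \eqref{e:chi1} thus differ by $\ell(\Tor_1^Q(L,N))\geq0$.

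(2) The definition of a Serre lift says that Corollary~\ref{c:proper} applies to $L$ and $R$. Let $\p\in\Supp M$ have maximal dimension. If $L$ is a lift, then $\ell(M_\p)=\chi^{Q_\p}(L_\p,R_\p)$. If $Q$ is unramified, then so is $Q_\p$, and $\ell(M_\p)\geq\chi^{Q_\p}(L_\p,R_\p)$ as in (1). In both cases,
\[
e(M)=\sum_\p\ell(M_\p)\,e(Q/\p)\geq e(L)e(R).\qedhere
\]
\end{proof}

\begin{remark}\label{r:open}
The depth hypothesis in Theorem~\ref{t:B}(1) is used only for \eqref{e:chi1}. We do not know whether \eqref{e:chi1} holds for all modules over a ramified regular local ring.

The Length Conjecture predicts $\ell(M)\geq e(R)$ for each nonzero $R$-module $M$ of finite length and finite projective dimension. Every lift is a Serre lift \cite[Proposition 1.6]{KS}. So Theorem~\ref{t:B}(2) gives the stronger bound $\ell(M)\geq e(L)e(R)$ whenever such an $M$ has a lift $L$ to any regular local ring. Our method says nothing about modules without Serre lifts, which exist by \cite[Example 3.4]{KS}. The recent proof of Lech's conjecture \cite{OAIlech} yields a related bound on Dutta multiplicities, see \cite{KC}, which we have not used.
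\end{remark}

\section{Examples.}

We show that the term $\tau$ in Theorems~\ref{t:A} and~\ref{t:B} cannot be increased as a function of $\tau$, and that Proposition~\ref{p:key} needs a condition on $\Pi$.

\begin{example}
Let $Q$ be a regular local ring of dimension two with infinite residue field, and let $\m=(x,y)$. For instance, $Q$ may be the ramified ring $W(k)[[x,y]]/(p-xy)$. Take $r\geq1$ and $\lambda_1,\dots,\lambda_r\in Q$ with distinct residues, and put
\[
L=Q\Big/\Bigl(\prod_i(y-\lambda_ix)\Bigr),\qquad R=Q\Big/\Bigl(\prod_j(y-\lambda_jx-x^2)\Bigr).
\]
Both modules have multiplicity $r$. Their projectivized tangent cones consist of the same $r$ points, so $\tau(L,R)=r$. The ideal $(y-\lambda_ix,\ y-\lambda_jx-x^2)$ has colength one for $i\neq j$, and colength two for $i=j$. Hence
\[
\ell(L\otimes_QR)=\chi^Q(L,R)=r^2+r=e(L)e(R)+\tau(L,R).
\]
Equality therefore holds in Theorem~\ref{t:A}, and in Theorem~\ref{t:B}(1) with $M=L\otimes_QR$ and $N=R$. The bound $e(R)$ is only $r$.
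\end{example}

\begin{example}
Let $Q$ be geometric of dimension four, with $\m=(x_1,x_2,y_1,y_2)$. Let $Y$ and $Z$ be defined by $(y_1,y_2)$ and $(y_1-x_1^2,\ y_2-x_2^2)$. They are regular, their intersection multiplicity is $4$, and $W$ is a line. If we blow up $r$ points of this line, Lemma~\ref{l:blowup} gives
\[
\chi^X(Y_2,Z_2)=4-1-r.
\]
This is negative for $r\geq4$. Strict transforms can thus have negative intersection number after the second blow-up, and the hypothesis \eqref{e:star} cannot be dropped from Proposition~\ref{p:key}.
\end{example}

\end{document}
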